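\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{oproblem}[theorem]{Open Problem}

\begin{document}

\begin{abstract}
We show that isomorphism of finitely generated solvable groups is a universal countable Borel equivalence relation, solving a problem of Williams. This holds already for $2$-generator center-by-metabelian groups, and it holds also for bi-embeddability and for commensurability. In particular, finitely generated amenable groups are as hard to classify as arbitrary finitely generated groups. We further determine the complexity of isomorphism of finitely generated residually finite groups: it is not even weakly universal, but it is maximal among the relations which reduce to profinite actions of finitely generated groups. Finally, we construct residually finite groups of derived length $3$, all with the same finite quotients, whose isomorphism relation is not treeable. All three constructions rest on the rigidity of right-angled Coxeter groups of infinite rank, or of their nilpotent quotients equipped with a group of translations.
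\end{abstract}

\title[Coxeter Groups and Borel Reducibility]{Coxeter Groups and Borel Reducibility: the Solvable and the Residually Finite Case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Borel reducibility compares the difficulty of classification problems. Among the Borel equivalence relations with countable classes there are hardest ones, called \emph{universal}, and Thomas and Velickovic \cite{TV} proved that isomorphism of finitely generated groups is one of them. So are commensurability \cite{thomas} and bi-embeddability \cite{williams_qo}. The groups used in these proofs contain non-abelian free subgroups, and it is natural to ask whether classification becomes easier for amenable groups, or at least for solvable ones.

For metabelian groups it does, since by a theorem of Hall \cite{hall} there are only countably many finitely generated ones. In derived length $3$, Williams \cite{williams} proved that isomorphism is \emph{weakly} universal, which means that it contains a universal relation, and he left open whether it is universal. More recently, Kharlampovich, Miasnikov and Osin \cite[Corollary 1.6]{KMO} proved that isomorphism is not smooth on the smaller class of center-by-metabelian groups. To our knowledge these are the best lower bounds for solvable groups, and universality was not known for amenable groups either.

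In this paper we solve the problem of Williams. We prove that isomorphism, bi-embeddability and commensurability are universal on the $2$-generator center-by-metabelian groups (Theorem \ref{main} and Corollary \ref{main_cor}). The groups we use are central extensions of a single metabelian group by a group of order $2$. Thus the jump from countably many isomorphism types to maximal complexity takes place in the smallest possible step.

Our method comes from the work of Hyttinen and Paolini \cite{HP}. They use the \emph{rigidity} of right-angled Coxeter groups of infinite rank to turn classes of graphs with prescribed combinatorics into classes of groups with prescribed logical properties, and in particular to turn Borel reductions to graphs into Borel reductions to groups \cite[Section 3]{HP}. Their groups are neither finitely generated nor solvable. To obtain finite generation, we use graphs with a group of translations, and we adjoin the translations to the Coxeter group. To obtain solvability, we identify all the non-trivial commutators of Coxeter generators with one central involution. This quotient alone does not determine the graph, but together with the translations it does, up to a linear change of coordinates. The changes of coordinates then supply the action of a free group which is needed for universality. Some ingredients have a longer history: central extensions with prescribed commutators go back to Hall \cite{hall}, and central extensions are also the source of the examples in \cite{KMO}; the coding of graphs in nilpotent groups is due to Mekler \cite{mekler}; and extensions of Coxeter groups by graph automorphisms appear in Davis's reflection trick (see e.g. \cite{KLS}).

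We then apply the same method to residually finite groups, where the outcome is different. We show that a countable Borel equivalence relation reduces to isomorphism of finitely generated residually finite groups if and only if it reduces to a profinite action of a finitely generated group (Theorem \ref{rf}). By a theorem of Hjorth \cite{hjorth}, it follows that this isomorphism relation is not weakly universal (Corollary \ref{rf_cor}). Hence residually finite groups are strictly easier to classify than solvable ones.

In the last section we impose both conditions. Uncountable families of finitely generated residually finite groups with the same finite quotients were first found by Pyber \cite{pyber}, and solvable examples of derived length $4$ were given by Nikolov and Segal \cite{NS}. We obtain such a family in derived length $3$, which is the least possible, and its isomorphism relation is not treeable (Theorem \ref{both}).

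\section{Coxeter Groups}

Graphs are undirected and without loops, and $[x,y]=xyx^{-1}y^{-1}$.

\begin{definition} Let $\Gamma$ be a graph.
\begin{enumerate}[(1)]
\item The \emph{right-angled Coxeter group} $W_\Gamma$ has a generator $x_v$ for each vertex $v$, with the relations $x_v^2=1$, and $[x_u,x_v]=1$ for $u$ adjacent to $v$.
\item We let $U_\Gamma=W_\Gamma/[[W_\Gamma,W_\Gamma],W_\Gamma]$.
\end{enumerate}
\end{definition}

The following theorem, on which the reductions of \cite{HP} are based, holds for graphs of any cardinality.

\begin{theorem}[Castella \cite{castella}]\label{rigidity} If $W_\Gamma\cong W_{\Gamma'}$, then $\Gamma\cong\Gamma'$.
\end{theorem}

If $\Delta$ is an induced subgraph of $\Gamma$, then killing the generators outside $\Delta$ shows that $W_\Delta$ is a retract of $W_\Gamma$, and that $U_\Delta$ is a retract of $U_\Gamma$. In particular, whether a word is trivial depends only on the subgraph induced on its letters. Also, two distinct non-adjacent vertices generate a dihedral group of order $8$ in $U_\Gamma$, and so they do not commute. The group $U_\Gamma$ is locally finite, being nilpotent and generated by involutions.

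\begin{definition} Let $H$ be a group. An \emph{$H$-graph} is a graph on $H\times T$, with $T$ finite, which is invariant under left multiplication by $H$. We say that it is \emph{closed} if, for all $i,j\in T$, the set
$$C_{ij}=\{h\in H: (1,i) \text{ is equal or adjacent to } (h,j)\}$$
is closed in the profinite topology of $H$.
\end{definition}

Given an $H$-graph $\Gamma$ and $N\trianglelefteq H$, let $\Gamma/N$ be the graph on $(H/N)\times T$ in which two distinct vertices are adjacent when they have adjacent preimages. Comparing presentations, the quotient of $W_\Gamma\rtimes H$ by the normal closure of $N$ is $W_{\Gamma/N}\rtimes H/N$. The same holds with $U$ in place of $W$.

\begin{lemma}\label{closed} Let $H$ be finitely generated and residually finite, and let $\Gamma$ be a closed $H$-graph. Then $W_\Gamma\rtimes H$ and $U_\Gamma\rtimes H$ are finitely generated and residually finite.
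\end{lemma}

\begin{proof} Both groups are generated by $H$ and the elements $x_{(1,i)}$, for $i\in T$. An element with non-trivial image in $H$ survives in a finite quotient of $H$. Any other element $w\neq 1$ lies in $W_\Delta$ (resp. $U_\Delta$) for some finite induced subgraph $\Delta$. Choose $N\trianglelefteq H$ of finite index such that $\Delta$ maps injectively to $\Gamma/N$, and such that $h^{-1}h'N\cap C_{ij}=\emptyset$ whenever $(h,i)$ and $(h',j)$ are distinct non-adjacent vertices of $\Delta$. Then $\Delta$ maps isomorphically onto an induced subgraph of $\Gamma/N$, and so $w$ survives in $W_{\Gamma/N}\rtimes H/N$ (resp. $U_{\Gamma/N}\rtimes H/N$). The first group is residually finite, because Coxeter groups of finite rank are finitely generated and linear. The second is finite.
\end{proof}

\section{Countable Borel Equivalence Relations}

We refer to \cite{JKL} for background. A Borel equivalence relation on a standard Borel space is \emph{countable} if all its classes are countable.

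\begin{definition} Let $E$ and $E'$ be countable Borel equivalence relations.
\begin{enumerate}[(1)]
\item A \emph{homomorphism} from $E$ to $E'$ is a map $f$ such that $xEy$ implies $f(x)E'f(y)$. It is a \emph{reduction} if the converse implication also holds. We write $E\leq_B E'$ if there is a Borel reduction.
\item $E'$ is \emph{universal} if every countable Borel equivalence relation has a Borel reduction to $E'$.
\item $E'$ is \emph{weakly universal} if every countable Borel equivalence relation has a countable-to-one Borel homomorphism to $E'$.
\end{enumerate}
\end{definition}

Let $F_n$ be the free group of rank $n$, and let $E_\infty$ be the orbit relation of the action of $F_2$ on its power set $2^{F_2}$ by left translation.

\begin{theorem}[Dougherty, Jackson and Kechris \cite{DJK}]\label{DJK} $E_\infty$ is universal.
\end{theorem}

Let $\mathcal{G}_n\subseteq 2^{F_n}$ be the space of normal subgroups of $F_n$, where $N$ stands for the group $F_n/N$. The space $\mathcal{G}$ of finitely generated groups is the disjoint union of the $\mathcal{G}_n$. (The usual identification of $\mathcal{G}_n$ with a subset of $\mathcal{G}_{n+1}$ makes no difference to Borel reducibility.) Isomorphism, bi-embeddability and abstract commensurability are countable Borel equivalence relations on $\mathcal{G}$ (see \cite{TV,williams_qo,thomas}).

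\begin{definition} An action is \emph{profinite} if it is the inverse limit $\Omega=\varprojlim_k\Omega_k$ of a sequence of actions on finite sets. A countable Borel equivalence relation is of \emph{profinite type} if it is Borel reducible to the orbit relation of a profinite action of a finitely generated group.
\end{definition}

\begin{lemma}\label{unions} A disjoint union of countably many relations of profinite type is Borel reducible to the orbit relation of a single profinite action of $F_2$.
\end{lemma}

\begin{proof} A finitely generated group is a quotient of some subgroup $L\leq F_2$ of finite index. If it acts profinitely on $\Omega$, then the induced action of $F_2$ on $F_2\times_L\Omega$ is profinite, and $\omega\mapsto[1,\omega]$ is a reduction. So we may assume that we are given profinite $F_2$-spaces $\Omega^n=\varprojlim_k\Omega^n_k$. The finite $F_2$-sets $\Omega^0_k\sqcup\dots\sqcup\Omega^k_k\sqcup\{*\}$ form an inverse system, in which the new summand at each level is mapped to $*$. Its limit is $\bigsqcup_n\Omega^n\sqcup\{*\}$.
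\end{proof}

The next theorem is known. We include a short proof, following the idea of Epstein and Tsankov \cite{ET}.

\begin{theorem}[Hjorth \cite{hjorth}; see also \cite{ET}]\label{antimodular} A relation of profinite type is not weakly universal.
\end{theorem}

\begin{proof} Suppose otherwise. Reductions between countable relations are countable-to-one, and so there is a countable-to-one Borel homomorphism $f$ from $E_\infty$ to the orbit relation of a profinite action of a countable group on $\Omega=\varprojlim_k\Omega_k$. By the Lusin--Novikov theorem there is a Borel map $\iota:2^{F_2}\to\mathbb{N}$ such that $(f,\iota)$ is injective. Let $P_k(x)$ be the set of those $y$ such that $\iota(y)=\iota(x)$ and such that $f(y)$ and $f(x)$ have the same image in $\Omega_k$. This gives a refining sequence of countable Borel partitions which separates points, and hence generates the Borel sets.

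Let $\mu$ be the uniform product measure on $2^{F_2}$. Ignoring null cells, put $\xi_k(x,y)=\mu(P_k(x))^{-1/2}$ if $y\in P_k(x)$, and $\xi_k(x,y)=0$ otherwise. Then $\xi_k$ is a unit vector of $L^2(\mu\times\mu)$, and $\langle\xi_k,1\rangle=\int\mu(P_k(x))^{1/2}\,d\mu(x)$ tends to $0$.

Fix $g\in F_2$. Partition $2^{F_2}$ into countably many Borel sets $D$, on each of which $\iota(x)$ and $\iota(gx)$ are constant and $f(gx)=\delta_Df(x)$ for a fixed group element $\delta_D$. For $x\in D$ we have $g(P_k(x)\cap D)=P_k(gx)\cap gD$. Hence the integrand in
$$\langle \xi_k,g^{-1}\xi_k\rangle=\int\frac{\mu(gP_k(x)\cap P_k(gx))}{\mu(P_k(x))^{1/2}\,\mu(P_k(gx))^{1/2}}\,d\mu(x)$$
is at least the geometric mean of the density of $D$ in $P_k(x)$ and the density of $gD$ in $P_k(gx)$. By martingale convergence, both densities tend to $1$ for almost every $x\in D$. By Fatou's lemma, the inner products tend to $1$.

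Thus the orthogonal complement of the constants in $L^2(\mu\times\mu)$ has almost invariant unit vectors. But $F_2$ freely permutes the non-trivial characters of the compact group $2^{F_2}\times 2^{F_2}$, and so this complement is a multiple of the regular representation. This contradicts the non-amenability of $F_2$.
\end{proof}

\section{Solvable Groups}

In this section $S$ and $T$ denote non-empty subsets of $\Z^2-\{0\}$ which are closed under $u\mapsto-u$, and indicator functions take values in $\Z/2$. We let $M$ be the group ring of $\Z^2$ over $\Z/2$, with basis $\{t^u:u\in\Z^2\}$.

Let $\Gamma_S$ be the graph on $\Z^2$ in which $u\neq v$ are adjacent when $u-v\notin S$. We consider the following quotient of $W_{\Gamma_S}$:
$$V_S=\big\langle z,\ x_u\ (u\in\Z^2) \;\big|\; z \text{ central},\ z^2=x_u^2=1,\ [x_u,x_v]=z^{1_S(u-v)}\big\rangle.$$
We have $z\neq1$. To see this, order $\Z^2$ linearly, and let $\beta$ be the bilinear form on $M$ with $\beta(t^u,t^v)=1_S(u-v)$ for $u>v$ and $\beta(t^u,t^v)=0$ for $u\leq v$. The set $M\times\Z/2$ is a group under
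$$(f,\varepsilon)(f',\varepsilon')=(f+f',\ \varepsilon+\varepsilon'+\beta(f,f')),$$
and its elements $x_u=(t^u,0)$ and $z=(0,1)$ satisfy the relations.

Thus $V_S$ is a torsion group, its derived subgroup $\langle z\rangle$ has order $2$, and $V_S/\langle z\rangle=M$. Writing $\bar y$ for the image of $y\in V_S$ in $M$, we have
\begin{equation}\label{form}
[y,y']=z^{b_S(\bar y,\bar y')},
\end{equation}
where $b_S$ is the bilinear form given by $b_S(t^u,t^v)=1_S(u-v)$.

We now adjoin the translations. The semidirect product $V_S\rtimes\Z^2$ needs three generators, and so we use a different extension. Let $F$ be free on $a,b$, and identify $F/F'$ with $\Z^2$. For $u=(i,j)$, let $c_u=a^ib^j[a,b]b^{-j}a^{-i}$. The $c_u$ form a free basis of $F'$. Indeed, the elements $y_{i,j}=a^ib^jab^{-j}a^{-i-1}$ with $j\neq0$ form a Schreier basis, while $y_{i,0}=1$ and $c_{(i,j)}=y_{i,j}y_{i,j+1}^{-1}$. Let $\pi_S:F'\to V_S$ be the epimorphism given by $c_u\mapsto x_u$, and let $N_S$ be its kernel.

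We use two classical facts due to Nielsen (see e.g. \cite[Chapter 3]{MKS}): the natural map $\Aut(F)\to\GL_2(\Z)$ is onto, and every automorphism of $F$ sends $[a,b]$ to a conjugate of $[a,b]^{\pm1}$.

\begin{lemma}\label{equivariance} If $\varphi\in\Aut(F)$ induces $A\in\GL_2(\Z)$, then $\varphi(N_S)=N_{AS}$. In particular, $N_S$ is normal in $F$.
\end{lemma}

\begin{proof} Write $\varphi([a,b])=h[a,b]^{\pm1}h^{-1}$, and let $p$ be the image of $h$ in $\Z^2$. Then $\varphi(c_u)$ is conjugate in $F'$ to $c_{Au+p}^{\pm1}$. Hence $\pi_{AS}(\varphi(c_u))=x_{Au+p}z^{\varepsilon_u}$ for some $\varepsilon_u\in\Z/2$. The assignment $z\mapsto z$, $x_u\mapsto x_{Au+p}z^{\varepsilon_u}$ respects the defining relations, and it defines an isomorphism $\psi:V_S\to V_{AS}$. Since $\psi\pi_S=\pi_{AS}\varphi$ on $F'$, we get $\varphi(N_S)=N_{AS}$. For inner $\varphi$ the matrix $A$ is the identity.
\end{proof}

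\begin{definition} We let $G(S)=F/N_S$.
\end{definition}

The derived subgroup of $G(S)$ is $V_S$, and $G(S)/V_S=\Z^2$. The second derived subgroup is $\langle z\rangle$, which is normal of order $2$, and hence central. The quotient $G(S)/\langle z\rangle$ is the metabelian group $F/\langle y^2:y\in F'\rangle$, which does not depend on $S$. Finally, conjugation by an element with image $u\in\Z^2$ acts on $M$ as multiplication by $t^u$.

The next lemma takes the place of Theorem \ref{rigidity}. It recovers information about the graph even from an embedding of a subgroup of finite index.

\begin{lemma}\label{virtual} Suppose that a subgroup of finite index of $G(S)$ embeds in $G(T)$. Then there are $A\in\GL_2(\Q)$, a subgroup $L\leq\Z^2$ of finite index with $AL\subseteq\Z^2$, and finitely supported functions $\gamma,\gamma':\Z^2\to\Z/2$ with $\gamma(0)=1$, such that
\begin{equation}\label{convolution}
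\sum_{d\in\Z^2}\gamma(d)\,1_S(u+d)=\sum_{d\in\Z^2}\gamma'(d)\,1_T(Au+d)\quad\text{for all }u\in L.
\end{equation}
\end{lemma}

\begin{proof} Let $H\leq G(S)$ have finite index, let $\theta:H\to G(T)$ be an embedding, and let $L$ be the image of $H$ in $\Z^2$. The subgroups $V_S$ and $V_T$ consist exactly of the elements of finite order, and so $\theta^{-1}(V_T)=H\cap V_S$. Thus $\theta$ induces an injective homomorphism $L\to\Z^2$, which is the restriction of some $A\in\GL_2(\Q)$.

Choose distinct $p,q,r\in\Z^2$ such that $x_p$, $x_q$ and $x_r$ lie in the same left coset of $H$. Then $y=x_px_q$ and $y'=x_px_r$ belong to $H$. Let $h\in H$ have image $u\in L$. By (\ref{form}), the exponent of $z$ in $[hyh^{-1},y']$ is
$$1_S(u)+1_S(u+p-r)+1_S(u+q-p)+1_S(u+q-r).$$
This has the form of the left side of (\ref{convolution}), and $\gamma(0)=1$ because $p,q,r$ are distinct. Let $f$ and $f'$ be the images of $\theta(y)$ and $\theta(y')$ in $M$. The exponent of $z$ in $\theta([hyh^{-1},y'])$ is $b_T(t^{Au}f,f')$. By bilinearity, this has the form of the right side of (\ref{convolution}), with $\gamma'$ depending only on $f$ and $f'$. Since $\theta$ is injective, one exponent vanishes exactly when the other does, and so they are equal in $\Z/2$.
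\end{proof}

We need sets $S$ so sparse that only the terms with $d=0$ matter in (\ref{convolution}), and so asymmetric that only the intended matrices $A$ can occur. For a non-zero vector $w=(w_1,w_2)$, let $[w]=w_1/w_2\in\mathbb{R}\cup\{\infty\}$ be its direction. Matrices act on directions by M\"obius transformations.

Let $K=\{0,3,6,12\}$, and let $k\mapsto k^*$ exchange $0$ with $3$, and $6$ with $12$. For $k\in K$ put
$$g_k=\begin{pmatrix}k&-kk^*-1\\1&-k^*\end{pmatrix}\in\SL_2(\Z),\qquad\text{so that}\quad g_k(x)=k-\frac1{x-k^*}.$$
Notice that $g_k^{-1}=-g_{k^*}$. Let $\Lambda=\langle g_0,g_6\rangle$, and let $O$ be the $\Lambda$-orbit of $\infty$.

\begin{lemma}\label{schottky}
\begin{enumerate}[(a)]
\item $\Lambda$ is free on $g_0,g_6$, and it acts freely on $O$.
\item No point of $\Q\cup\{\infty\}$ is an accumulation point of $O$.
\item If $A\in\GL_2(\Q)$ and $AO=O$, then $A$ is a scalar multiple of an element of $\Lambda$.
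\end{enumerate}
\end{lemma}

\begin{proof} We prove (a). Let $I_k=[k-\frac12,k+\frac12]$. A non-empty reduced word in $g_0,g_6$ acts as $g_{k_1}\cdots g_{k_n}$, where $k_{i+1}\neq k_i^*$ for all $i<n$. We have $g_k(\infty)=k$. Also, $g_k(I_l)\subseteq I_k$ for $l\neq k^*$, since $|x-k^*|\geq\frac52$ on $I_l$. Hence the word sends $\infty$ into $I_{k_1}$, and so it does not fix $\infty$. This gives (a), and it also shows that
$$K\subseteq O-\{\infty\}\subseteq\bigcup_{k\in K}I_k.$$

We prove (b). The set of accumulation points of $O$ is $\Lambda$-invariant and is contained in $\bigcup_kI_k$. Suppose that it contains a rational number, and choose one, say $r\in I_k$, with least denominator $q$. Write $r-k=p/q$, so that $|p|\leq q/2$. Then $g_k^{-1}(r)=k^*-q/p$ is either $\infty$ or a rational number with denominator less than $q$. Both are impossible.

We prove (c). Multiplying by an element of $\Lambda$, we may assume that $A$ fixes $\infty$. Then $A$ acts as $x\mapsto\alpha x+\beta$ and permutes the bounded set $O_0=O-\{\infty\}$. Since $O_0$ has positive diameter, $\alpha=\pm1$. If $\alpha=-1$, then $\beta=\inf O_0+\sup O_0\in[11,13]$, and so $A$ sends $3\in O_0$ into $[8,10]$, which is disjoint from $O_0$. Hence $\alpha=1$, and $\beta=0$ by boundedness. Thus $A$ is scalar.
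\end{proof}

Let $e=(1,0)$. By Lemma \ref{schottky}(a), the vectors $ge$, for $g\in\Lambda$, have pairwise distinct directions.

\begin{definition} For $X\subseteq\Lambda$, we let
$$B_X=\{\pm ge:g\in\Lambda\}\cup\{\pm2ge:g\in X\},\qquad S_X=\{n!\,w:n\geq1,\ w\in B_X\}.$$
\end{definition}

\begin{lemma}\label{sparse} Let $X\subseteq\Lambda$, $w\in\Q^2-\{0\}$ and $d\in\Z^2$. For all sufficiently large $n$, we have $n!\,w+d\in S_X$ if and only if $d=0$ and $w\in B_X$.
\end{lemma}

\begin{proof} It suffices to show that if $n!\,w+d\in S_X$ for infinitely many $n$, then $d=0$ and $w\in B_X$. The directions of these vectors lie in $O$ and converge to $[w]$. By Lemma \ref{schottky}(b), they are eventually equal to $[w]$. At most four elements of $B_X$ have this direction. So there is a fixed $w'\in B_X$ such that, for infinitely many $n$,
$$n!\,w+d=m_n!\,w'.$$
Clearly $m_n\to\infty$. Hence $d=m_n!\,w'-n!\,w$ is divisible in $\Z^2$ by every positive integer, and so $d=0$. Now the ratio $n!/m_n!$ is constant. If $m_n\neq n$, this ratio is at least $n$ or at most $1/n$. Thus $m_n=n$ for large $n$, and $w=w'$.
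\end{proof}

\begin{theorem}\label{main} The map $X\mapsto N_{S_X}$ from $2^\Lambda$ to $\mathcal{G}_2$ is Borel, and for $X,Y\subseteq\Lambda$ the following are equivalent:
\begin{enumerate}[(i)]
\item $Y=gX$ for some $g\in\Lambda$;
\item $G(S_X)\cong G(S_Y)$;
\item some subgroup of finite index of $G(S_X)$ embeds in $G(S_Y)$.
\end{enumerate}
\end{theorem}

\begin{proof} Whether a given element of $F$ belongs to $N_S$ depends on finitely many values of $1_S$, and each value of $1_{S_X}$ depends on at most one value of $1_X$. So the map is in fact continuous.

If $Y=gX$, then $S_Y=gS_X$. Lifting $g$ to an automorphism of $F$ and applying Lemma \ref{equivariance}, we get (ii). Clearly (ii) implies (iii).

Assume (iii), and let $A,L,\gamma,\gamma'$ be given by Lemma \ref{virtual}. Let $w\in\Q^2-\{0\}$. For large $n$ we have $n!\,w\in L$, and so we can put $u=n!\,w$ in (\ref{convolution}). Applying Lemma \ref{sparse} to each of the finitely many terms, we obtain
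$$1_{B_X}(w)=\gamma'(0)\,1_{B_Y}(Aw).$$
Taking $w=e$ shows that $\gamma'(0)=1$, and therefore $AB_X=B_Y$. Passing to directions gives $AO=O$. By Lemma \ref{schottky}(c), $A=\lambda g$ with $\lambda\in\Q-\{0\}$ and $g\in\Lambda$. Thus $\lambda B_{gX}=B_Y$. In both $B_{gX}$ and $B_Y$ the shortest vectors on the line $\Q e$ are $\pm e$, and so $\lambda=\pm1$. Hence $B_{gX}=B_Y$, which means that $gX=Y$.
\end{proof}

\begin{corollary}\label{main_cor} Isomorphism, bi-embeddability and commensurability are universal countable Borel equivalence relations on the space of $2$-generator center-by-metabelian groups. Consequently, they are universal on the finitely generated solvable groups of derived length $3$, and on the finitely generated amenable groups.
\end{corollary}

\begin{proof} Each of the three relations follows from (ii) and implies (iii) of Theorem \ref{main}. Since $\Lambda\cong F_2$, the result follows from Theorem \ref{DJK}.
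\end{proof}

\section{Residually Finite Groups}

Let $F_n(k)$ be the intersection of the subgroups of $F_n$ of index at most $k$. This is a characteristic subgroup of finite index. The group $F_n/N$ is residually finite exactly when $N=\bigcap_kNF_n(k)$, which is a Borel condition on $N$. We denote by $\cong_{rf}$ the isomorphism relation on the residually finite members of $\mathcal{G}$.

\begin{proposition}\label{upper} The relation $\cong_{rf}$ is of profinite type.
\end{proposition}

\begin{proof} Given a group in $\mathcal{G}$, we can select in a Borel way a generating tuple of least possible length. So $\cong_{rf}$ reduces to the disjoint union of its restrictions to the spaces $\mathcal{G}_n$. By Lemma \ref{unions}, it suffices to treat each $n$ separately.

We use a standard argument with Nielsen transformations. For $N\in\mathcal{G}_n$, let $\tilde N\in\mathcal{G}_{2n}$ be obtained by adding $n$ trivial generators. If $\bar g$ and $\bar h$ are generating $n$-tuples of the same group, then Nielsen transformations lead from $(\bar g,\bar 1)$ to $(\bar g,\bar h)$, then to $(\bar 1,\bar h)$, and then to $(\bar h,\bar 1)$. Hence $F_n/N\cong F_n/N'$ if and only if $\tilde N$ and $\tilde N'$ lie in the same orbit of the finitely generated group $\Aut(F_{2n})$.

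Let $\Omega_k$ be the finite set of normal subgroups of $F_{2n}/F_{2n}(k)$, and map $\Omega_{k+1}$ to $\Omega_k$ by taking images. Then $\Aut(F_{2n})$ acts profinitely on $\Omega=\varprojlim_k\Omega_k$. The map
$$\mathcal{G}_{2n}\to\Omega,\qquad N\mapsto\big(NF_{2n}(k)/F_{2n}(k)\big)_k$$
is Borel and equivariant, and it is injective on the invariant set of residually finite groups. On that set it is therefore a reduction of the orbit relations.
\end{proof}

For the converse we use the Coxeter groups themselves. Let $H=F_2\times\Z$, with generators $h_1,h_2,h_3$. Given $C\subseteq H$, we define an $H$-graph $\Delta_C$ as follows. Start with the vertices $(h,\tau)$, where $h\in H$ and $\tau$ is one of the eight \emph{types} $p,q,c_1,c_2,c_3,d_1,d_2,d_3$. Then:
\begin{enumerate}[(1)]
\item for $h\in H$ and $i=1,2,3$, add the path $(h,p),(h,c_i),(h,d_i),(hh_i,p)$;
\item for $h\in H$ and $s\in C$, join $(h,q)$ to $(hs,p)$;
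\item number the types from $2$ to $9$, and attach $j$ new vertices of degree one to each vertex whose type has number $j$.
\end{enumerate}
Let $J(C)=W_{\Delta_C}\rtimes H$. With the generators used in Lemma \ref{closed}, the map $C\mapsto J(C)\in\mathcal{G}$ is Borel.

\begin{lemma}\label{shift} $J(C)\cong J(C')$ if and only if $C'=kC$ for some $k\in H$.
\end{lemma}

\begin{proof} Suppose that $C'=kC$. Send $(h,q)$ to $(hk^{-1},q)$, move the attached vertices of degree one accordingly, and fix all other vertices. This is an $H$-equivariant isomorphism $\Delta_C\to\Delta_{C'}$, and so $J(C)\cong J(C')$.

Suppose that $J(C)\cong J(C')$. Since $H$ is torsion-free, $W_{\Delta_C}$ is the subgroup of $J(C)$ generated by the involutions. Hence $W_{\Delta_C}\cong W_{\Delta_{C'}}$, and Theorem \ref{rigidity} gives an isomorphism $\alpha:\Delta_C\to\Delta_{C'}$. The vertices of degree one are exactly those added in (3), and so $\alpha$ preserves types. Write $\alpha(h,p)=(\pi(h),p)$. By (1), $\pi(hh_i)=\pi(h)h_i$ for all $h$ and $i$, and so $\pi$ is left multiplication by $\pi(1)$. If $\alpha(1,q)=(h,q)$, then (2) gives $\pi(1)C=hC'$.
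\end{proof}

\begin{theorem}\label{rf} Let $E$ be a countable Borel equivalence relation. Then $E\leq_B\;\cong_{rf}$ if and only if $E$ is of profinite type.
\end{theorem}

\begin{proof} One direction follows from Proposition \ref{upper}. For the other, by Lemma \ref{unions} we may assume that $E$ is the orbit relation of a profinite action of $F_2$ on $\Omega$. Let $(D_n)_{n\geq1}$ list the clopen subsets of $\Omega$. For $\omega\in\Omega$ put
$$A_n(\omega)=\{g\in F_2:g^{-1}\omega\in D_n\},\qquad C_\omega=(F_2\times\{0\})\cup\bigcup_{n\geq1}\big(A_n(\omega)\times\{n!\}\big).$$
Each $A_n(\omega)$ is a union of cosets of the kernel of the action on some $\Omega_k$, and so it is clopen in the profinite topology.

We show that $C_\omega$ is closed in $H$. Let $(g,m)\notin C_\omega$, so that $m\neq0$. Choose $j$ with $|m|+(j-1)!<j!$. Modulo $j!$, every element of $\{0\}\cup\{n!:n\geq1\}$ is congruent to one of $0,1!,\dots,(j-1)!$, and all the $n!$ with $n\geq j$ are congruent to $0$. So $m+j!\,\Z$ contains no element of this set other than possibly $m$. If $m$ is not a factorial, then $F_2\times(m+j!\,\Z)$ is a neighborhood of $(g,m)$ disjoint from $C_\omega$. If $m=n!$, then $(F_2-A_n(\omega))\times(m+j!\,\Z)$ is such a neighborhood.

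The sets $C_{ij}$ of the graph $\Delta_{C_\omega}$ are finite, or equal to $C_\omega$ or to $C_\omega^{-1}$. So this graph is closed, and $J(C_\omega)$ is residually finite by Lemma \ref{closed}.

We have $C_{g\omega}=(g,0)C_\omega$ for $g\in F_2$. Conversely, suppose that $C_{\omega'}=(g,m)C_\omega$. Comparing the least second coordinates gives $m=0$. Thus $A_n(\omega')=A_n(g\omega)$ for all $n$, so that $\omega'$ and $g\omega$ lie in the same clopen sets and are equal. By Lemma \ref{shift}, the Borel map $\omega\mapsto J(C_\omega)$ reduces $E$ to $\cong_{rf}$.
\end{proof}

\begin{corollary}\label{rf_cor} The relation $\cong_{rf}$ is not weakly universal. In particular, it lies strictly below isomorphism of $2$-generator center-by-metabelian groups in the order $\leq_B$.
\end{corollary}

\begin{proof} Combine Proposition \ref{upper}, Theorem \ref{antimodular} and Corollary \ref{main_cor}.
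\end{proof}

\section{Residually Finite Solvable Groups}

By Corollary \ref{rf_cor}, the groups in Theorem \ref{main} cannot be replaced by residually finite ones. We now show that, nevertheless, residually finite groups of derived length $3$ are hard to classify, even when their finite quotients are given.

For $C\subseteq\Z^3$ with $0\in C=-C$, let $\Theta_C$ be the graph on $\Z^3$ in which $u\neq v$ are adjacent when $u-v\in C$. Let $P(C)=U_{\Theta_C}\rtimes\Z^3$. This is a $4$-generator group of derived length at most $3$, and it depends on $C$ in a Borel way.

\begin{lemma}\label{linear} $P(C)\cong P(C')$ if and only if $C'=AC$ for some $A\in\GL_3(\Z)$.
\end{lemma}

\begin{proof} The condition is clearly sufficient. Conversely, let $\theta:P(C)\to P(C')$ be an isomorphism. It maps the torsion subgroup $U_{\Theta_C}$ onto $U_{\Theta_{C'}}$, and so it induces some $A\in\GL_3(\Z)$. The abelianization of each torsion subgroup is the group ring $R$ of $\Z^3$ over $\Z/2$, and $\theta$ induces an additive bijection $\bar\theta$ of $R$ with $\bar\theta(t^uf)=t^{Au}\bar\theta(f)$. Hence $\bar\theta(1)$ generates $R$ as an $R$-module. The units of this Laurent polynomial ring are the monomials, and so $\bar\theta(1)=t^v$ for some $v$. Thus $\theta(x_u)$ is $x_{Au+v}$ times a central element. Since $x_u$ commutes with $x_0$ exactly when $u\in C$, we get $C'=AC$.
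\end{proof}

A countable Borel equivalence relation is \emph{treeable} if its classes are the connected components of an acyclic Borel graph. Smooth and hyperfinite relations are treeable, and treeability passes downward under $\leq_B$ \cite{JKL}. By Adams and Spatzier \cite{AS}, the orbit relation of a free ergodic probability measure preserving action of an infinite Kazhdan group is not treeable.

\begin{theorem}\label{both} There is a Borel family of $4$-generator residually finite groups of derived length at most $3$, all with the same finite quotients, on which isomorphism is not treeable.
\end{theorem}

\begin{proof} Fix a prime $p$, and let $\Z_p$ be the ring of $p$-adic integers. Let $(v_j)_{j\geq1}$ run periodically through the four vectors $e_1,e_2,e_3,e_1+e_2+e_3$, and put
$$D=\{0\}\cup\bigcup_{j\geq1}D_j,\qquad D_j=\pm\big(p^jv_j+p^{2j}\Z_p^3\big).$$
The set $D$ is closed in $\Z_p^3$, while $D-\{0\}$ is open in $\Z_p^3$ and dense in $D$. For $k\in\SL_3(\Z_p)$, let $C_k=\Z^3\cap kD$. Then $C_k$ is dense in $kD$, and it is closed in the profinite topology of $\Z^3$. By Lemma \ref{closed}, $P(C_k)$ is residually finite.

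We compute the isomorphism relation. The elements of $D_j$ have valuation exactly $j$. So if $g\in\GL_3(\Z_p)$ preserves $D$, then it preserves each $D_j$, and $gv_j\equiv\pm v_j\pmod{p^j}$. It follows that $gv=\pm v$ for each of the four vectors, and hence that $g=\pm1$. Therefore, for $A\in\GL_3(\Z)$,
$$AC_k=C_{k'}\iff AkD=k'D\iff k'=\pm Ak.$$
By Lemma \ref{linear}, $P(C_k)\cong P(C_{k'})$ if and only if $k'\in\SL_3(\Z)k$. The Kazhdan group $\SL_3(\Z)$ is dense in $\SL_3(\Z_p)$, and so its translation action is free, ergodic and preserves Haar measure. Thus isomorphism is not treeable on our family.

We compare the finite quotients. Every finite quotient of $P(C_k)$ factors through a group
$$P_m(k)=U_{\Theta_{C_k}/m\Z^3}\rtimes(\Z/m)^3,$$
for some $m\geq1$, and this group is determined by the image of $C_k$ in $(\Z/m)^3$. Write $m=p^rm'$, with $m'$ prime to $p$. Every residue class modulo $p^r$ which meets $kD$ contains a non-empty open subset of $\Z_p^3$ lying in $kD$. By the Chinese remainder theorem, the image of $C_k$ in $(\Z/p^r)^3\times(\Z/m')^3$ is therefore
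$$(kD\bmod p^r)\times(\Z/m')^3.$$
The automorphism $(k,\mathrm{id})$ carries the image of $C_1$ to this set. Hence $P_m(k)\cong P_m(1)$ for all $m$, and all the groups $P(C_k)$ have the same finite quotients.
\end{proof}

The groups used in Theorem \ref{rf} are not amenable, and this leads to our final question.

\begin{oproblem} Is every relation of profinite type Borel reducible to isomorphism of finitely generated residually finite solvable groups, or at least to isomorphism of finitely generated residually finite amenable groups?
\end{oproblem}

\end{document}
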